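\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}

\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\p}{\partial}

\begin{document}

\title[Phaseless inverse scattering]{Uniqueness in phaseless inverse scattering for a magnetic Schr\"odinger operator with bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the differential cross section of a magnetic Schr\"odinger operator on $\R^n$, $n\ge 3$, with real compactly supported $L^\infty$ potentials, known on an interval of energies, determines the magnetic field and the electric potential up to a translation. No reference scatterer, symmetry or smallness is needed. We impose one explicit generic condition at zero energy, which can be dropped when the electric potential is nonnegative. If the scattering length is finite and nonzero, a single low energy leaves at most two candidates. A sound-soft obstacle is determined up to a translation by the modulus of its far field at a single low frequency.
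\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $n\ge 3$, and let $\mathcal V$ be the set of pairs $(A,q)$, where $A\in L^\infty(\R^n,\R^n)$ and $q\in L^\infty(\R^n,\R)$ have compact support. To such a pair we attach the magnetic Schr\"odinger operator
\[
L_{A,q}=\sum_{j=1}^n(D_j+A_j)^2+q:\ H^1_{\rm loc}(\R^n)\to H^{-1}_{\rm loc}(\R^n),\qquad D=-i\nabla .
\]
For $k>0$ and $\omega\in\Sp$, the equation $L_{A,q}u=k^2u$ has a unique solution such that
\[
u(x)=e^{ikx\cdot\omega}+\gamma_{n,k}\frac{e^{ik|x|}}{|x|^{(n-1)/2}}\big(f(k,k\theta,k\omega)+o(1)\big),\quad \theta=\frac{x}{|x|},\quad |x|\to\infty .
\]
Here $f$ is the scattering amplitude, and $\gamma_{n,k}\ne0$ is a constant, chosen so that \eqref{eq_def_f} below holds. A scattering experiment counts particles. What it measures is the differential cross section
\[
\sigma_{A,q}(k,\theta,\omega)=|\gamma_{n,k}f(k,k\theta,k\omega)|^2,
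\]
and the phase of $f$ is lost. The phaseless inverse scattering problem is to find the coefficients of $L_{A,q}$ from $\sigma_{A,q}$.

Two changes of the coefficients cannot be detected. Adding to $A$ the gradient of a compactly supported Lipschitz function does not affect $f$. Replacing $(A,q)$ by $(A,q)(\cdot-y)$, $y\in\R^n$, multiplies $f$ by $e^{-iky\cdot(\theta-\omega)}$. We therefore call $(A_1,q_1)$ and $(A_2,q_2)$ \emph{equivalent} if
\[
dA_2=dA_1(\cdot-y)\quad\text{and}\quad q_2=q_1(\cdot-y)\quad\text{for some }y\in\R^n,
\]
where the magnetic field $dA$ is the distributional exterior derivative of the one-form $A$. The question is whether the cross section determines the equivalence class. A pair with $dA=0$ and $q=0$ will be called \emph{trivial}.

When the phase is available, the problem is well understood, and one energy is enough. See \cite{SU,Nov88} for $A=0$ and \cite{NSU,ER,PSU} for regular magnetic potentials. For the class $\mathcal V$ this follows from the next result of Krupchyk and Uhlmann \cite[Theorem 1.1]{KU}, which we shall use.

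\begin{thmA}
Let $\Omega\subset\R^n$, $n\ge3$, be open and bounded, and let $A_j,q_j$, $j=1,2$, be of class $L^\infty(\Omega)$. If the $H^1(\Omega)$ solutions of $L_{A_1,q_1}u=0$ and of $L_{A_2,q_2}u=0$ have the same set of Cauchy data on $\p\Omega$, then $dA_1=dA_2$ and $q_1=q_2$ in $\Omega$.
\end{thmA}

Later work on inverse boundary problems has reached rougher coefficients \cite{Hab,CJLT}, and a result for general smooth metrics and connections is given in the preprint \cite{OAI}. The data in all these results include the phase.

Much less is known without the phase. The problem is a classical one, see \cite[Chapter X]{CS}. In the Born approximation with $A=0$ it amounts to finding $q$ from $|\hat q|$, and uniqueness fails badly: one cannot tell $q$ from $-q$ or from $q(-\,\cdot)$, nor $g*h$ from $g*h(-\,\cdot)$. Any positive answer must therefore come from multiple scattering. Newton \cite{New} and Martin \cite{Mar} used the unitarity of the scattering matrix to recover $f$, up to the replacement $f\mapsto-\bar f$, when $|f|$ is small and nearly constant. Crichton \cite{Cr} showed that unitarity alone is not sufficient in general, and Itzykson and Martin \cite{IM} limited the ambiguity for entire amplitudes. These works are mainly concerned with rotationally invariant amplitudes, for which unitarity is an equation for $\Im f$. A semiclassical result for radial repulsive potentials is given in \cite{Nic}.

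For general potentials, the uniqueness theorems known to us use other measurements. Examples are the intensity of the near field or of the total field \cite{Kl,Nov15}, cross sections in the presence of known reference scatterers \cite{Nov16}, and far field intensities for superpositions of two incident waves \cite{XZZ}. The corresponding question for obstacles was studied in \cite{KR}, with positive results for convex obstacles at high frequencies \cite{Maj} and for small balls \cite{LZ}.

In this paper we prove uniqueness from the cross section alone. We say that $(A,q)\in\mathcal V$ is \emph{nondegenerate} if the equation $L_{A,q}u=0$ in $\R^n$ has no nonzero solution which is constant near infinity, and no nonzero solution which is $\mathcal O(|x|^{1-n})$ at infinity. For $n=3$ and $n=4$, the second requirement says that zero is not an eigenvalue.

\begin{thm}
\label{thm_main}
Let $(A_1,q_1),(A_2,q_2)\in\mathcal V$, and assume that $(A_1,q_1)$ is nondegenerate or that $q_1\ge0$. Let $I\subset(0,\infty)$ have an accumulation point in $(0,\infty)$, and let $\Gamma\subset\Sp\times\Sp$ be open and nonempty. If $\sigma_{A_1,q_1}=\sigma_{A_2,q_2}$ on $I\times\Gamma$, then $dA_2=dA_1(\cdot-y)$ and $q_2=q_1(\cdot-y)$ for some $y\in\R^n$.
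\end{thm}

No condition is imposed on the second pair, and both operators may have bound states.

We say that $(A,q)$ is \emph{strongly nondegenerate} if no nonzero solution of $L_{A,q}u=0$ tends to $0$ at infinity, and the solution which tends to $1$ is not $1+\mathcal O(|x|^{1-n})$. Thus zero is neither an eigenvalue nor a resonance, and the scattering length is not zero. By Lemma \ref{lem_generic}, this condition implies nondegeneracy, holds on an open dense set, and holds for all nontrivial pairs with $q\ge0$. Under it, one energy is almost enough.

\begin{thm}
\label{thm_one}
Let $(A_1,q_1)\in\mathcal V$ be strongly nondegenerate. Then there is $k_0>0$, depending only on $(A_1,q_1)$, such that the following holds for each $0<k<k_0$. The pairs $(A_2,q_2)\in\mathcal V$ with $\sigma_{A_2,q_2}(k,\cdot,\cdot)=\sigma_{A_1,q_1}(k,\cdot,\cdot)$ form at most two equivalence classes. Such a pair is equivalent to $(A_1,q_1)$ in each of the following cases:
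\begin{itemize}
\item[(i)] $\Re f(k,k\omega,k\omega)$ has the same sign for the two pairs, for some $\omega\in\Sp$;
\item[(ii)] $A_1=A_2=0$, and $q_1,q_2$ are both nonnegative or both nonpositive.
\end{itemize}
\end{thm}

The method applies to obstacles as well, and then no exceptional case remains. By an obstacle we mean the closure of a nonempty bounded open set in $\R^3$ with $C^2$ boundary and connected exterior. We impose the Dirichlet boundary condition.

\begin{thm}
\label{thm_obst}
For every obstacle $K_1$ there is $k_0>0$ with the following property. Let $K_2$ be an obstacle whose scattering amplitude has the same modulus as that of $K_1$ for all $\theta,\omega\in\mathbb S^2$, either at one wave number $k\in(0,k_0)$, or on a set of wave numbers with an accumulation point in $(0,\infty)$. Then $K_2$ is a translate of $K_1$.
\end{thm}

We do not know whether Theorem \ref{thm_main} holds when both pairs are degenerate. We also do not know whether the second class in Theorem \ref{thm_one} ever occurs, or what happens at a single energy which is not small.

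The main step of the proofs is the identity \eqref{eq_key}, which follows from unitarity and $|f_1|=|f_2|$. Each side is essentially a product of two factors, measuring how far $f_2/f_1$ and $-\bar f_2/f_1$ are from the form $a(\theta)/a(\omega)$. We evaluate the identity at complex momenta which tend to null vectors as $k\to0$. The right hand side then vanishes to higher order than the left hand side, unless one of the factors is zero. Next, a Carleman estimate and Liouville's theorem show that $a$ is the phase of a translation. Finally, analyticity in $k$ excludes the conjugate alternative, and Theorem A applies. The use of unitarity at low energy is due to Newton and Martin. The triangles and quartic products behind \eqref{eq_key} are familiar from the study of finite unitary matrices with given moduli \cite{BD,JS,AMM}.

Section \ref{sec_amp} contains the Carleman estimate and the basic properties of the amplitude. Section \ref{sec_unsc} deals with incident waves which are not scattered, and the phase is recovered in Section \ref{sec_phase}. Theorem \ref{thm_main} is proved in Section \ref{sec_main}, and Theorems \ref{thm_one} and \ref{thm_obst} in Section \ref{sec_one}.

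\section{A Carleman estimate and the scattering amplitude}
\label{sec_amp}

Throughout, $B=B(0,R)$ is an open ball containing the supports of all potentials under consideration. The product $\xi\cdot\eta$ on $\C^n$ and the duality $\langle\cdot,\cdot\rangle$ are bilinear. We write $\eta^2=\eta\cdot\eta$ and $e_\eta(x)=e^{ix\cdot\eta}$, and $\|\cdot\|$ is the $L^2$ norm. We have $L=L_{A,q}=-\Delta+V$, where
\[
\langle Vu,v\rangle=\int\big(A\cdot(vDu-uDv)+(A^2+q)uv\big)\,dx .
\]
The operator $V$ is compact from $H^1(B)$ to the space $H^{-1}_{\bar B}$ of elements of $H^{-1}(\R^n)$ supported in $\bar B$, and $\langle Vu,\bar v\rangle$ is a Hermitian form. For $\eta\in\C^n$ we set
\[
P_\eta=e_{-\eta}\circ(L-\eta^2)\circ e_\eta=L+2\eta\cdot(D+A).
\]
Let $\|v\|_{s,\tau}=\|(\tau^2-\Delta)^{s/2}v\|$. For $\eta^2=0$, the following estimate is \cite[Proposition 2.2]{KU} with a linear weight. We need it for all complex $\eta$, and we use a Gaussian weight in the manner of Tr\`eves \cite{Tr}.

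\begin{prop}
\label{prop_carleman}
There is $C>0$ such that for all $\eta\in\C^n$ with $\tau=|\eta|$ large enough,
\begin{equation}
\label{eq_carleman}
\|v\|_{1,\tau}\le C\tau\|P_\eta v\|_{-1,\tau},\qquad v\in H^1_0(B).
\end{equation}
\end{prop}

\begin{proof}
Let $N\ge1$, and let $\tau$ be large depending on $N$. In this proof, $C$ is independent of $N$ and $\eta$. Put $X=D+\Re\eta$, $Y=\Im\eta+Nx$, and
\[
P^0=e^{N|x|^2/2}(-\Delta+2\eta\cdot D)e^{-N|x|^2/2}=(X+iY)^2-\eta^2=S+iS',
\]
where $S=X^2-Y^2-\Re(\eta^2)$ and $S'=X\cdot Y+Y\cdot X-\Im(\eta^2)$ are symmetric. Since $[X_j,Y_l]=-iN\delta_{jl}$, we have $i[S,S']=4N(X^2+Y^2)$. Hence, for $w\in H^2$ supported in $2B$,
\[
\|P^0w\|^2\ge\|Sw\|^2+4N(\|Xw\|^2+\|Yw\|^2).
\]
Moreover,
\[
\|Xw\|^2+\|Yw\|^2=\langle Sw,\bar w\rangle+(\tau^2+\mathcal O_N(\tau))\|w\|^2,
\]
and $\|Sw\|^2+4N\langle Sw,\bar w\rangle\ge-4N^2\|w\|^2$. So $\|P^0w\|^2$ dominates both $N\tau^2\|w\|^2$ and $N\|Xw\|^2$, which gives
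\begin{equation}
\label{eq_carl_0}
\sqrt N\,\|w\|_{1,\tau}\le C\|P^0w\|.
\end{equation}

Now let $w\in H^1_0(B)$ and $g=P^0w$. Take $\chi\in C_0^\infty(2B)$ equal to $1$ near $\bar B$, and put $w'=\chi(\tau^2-\Delta)^{-1}g$. On $2B$, the operator $P^0-(\tau^2-\Delta)$ has first order coefficients bounded by $C\tau$ and zeroth order coefficient bounded by $C\tau^2$. Therefore
\[
\|w'\|_{1,\tau}\le C\|g\|_{-1,\tau},\qquad \|P^0(w-w')\|\le C\tau\|g\|_{-1,\tau}.
\]
By elliptic regularity $w-w'\in H^2$, and \eqref{eq_carl_0} yields
\[
\|w\|_{1,\tau}\le C\tau N^{-1/2}\|P^0w\|_{-1,\tau}.
\]
Finally, $e^{N|x|^2/2}P_\eta e^{-N|x|^2/2}=P^0+V+2A\cdot(\eta+iNx)$, and
\[
\|(V+2A\cdot(\eta+iNx))w\|_{-1,\tau}\le C\tau^{-1}\|w\|_{1,\tau}.
\]
We fix $N$ so large that this term can be absorbed, and take $w=e^{N|x|^2/2}v$.
\end{proof}

Every $z\in\C$ equals $\eta^2$ for some arbitrarily large $\eta$. Hence $(L-z)u=0$ has no nonzero solution in $H^1_0(B)$. Thus $P_\eta:H^1_0(B)\to H^{-1}(\R^n)$ is injective for all $\eta\in\C^n$. Being a compact perturbation of $1-\Delta$, it is bounded from below, locally uniformly in $\eta$.

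Let $R_0(k):H^{-1}_{\bar B}\to H^1(B)$ be given by convolution with the outgoing fundamental solution of $-\Delta-k^2$. The series for the Hankel function shows that
\begin{equation}
\label{eq_R0}
R_0(k)=E_1(k)+k^{n-2}\log k\,E_2(k),
\end{equation}
with entire operator valued functions $E_1,E_2$, and $E_2=0$ for odd $n$. So $R_0$ is holomorphic on the Riemann surface $\Lambda$ of the logarithm. For $k>0$ we write $-k$ for $e^{i\pi}k$. The kernels of $R_0(\pm k)$ are complex conjugates, and $R_0(k)-R_0(-k)$ has the kernel
\begin{equation}
\label{eq_stone}
ic_k\int_{\Sp}e^{ik\nu\cdot(x-y)}\,d\nu,\qquad c_k=\frac{k^{n-2}}{2(2\pi)^{n-1}}.
\end{equation}

If $k>0$ and $u+R_0(\pm k)Vu=0$, then $\Im\langle Vu,\bar u\rangle=0$ and \eqref{eq_stone} show that $\widehat{Vu}=0$ on $k\Sp$. By Rellich's lemma $u\in H^1_0(B)$, so $u=0$. By the analytic Fredholm theorem, $(1+R_0(k)V)^{-1}$ is a meromorphic family of operators on $H^1(B)$, $k\in\Lambda$, with no poles on the rays $\arg k=0,\pi$. We define
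\begin{equation}
\label{eq_def_f}
T_k(w,w')=\langle V(1+R_0(k)V)^{-1}w,w'\rangle,\qquad f(k,\xi,\eta)=T_k(e_\eta,e_{-\xi}).
\end{equation}
The function $f$ is entire of exponential type in $(\xi,\eta)$, and real analytic in $k>0$. We regard it as a function on $Q_k\times Q_k$, where
\[
Q_k=\{\xi\in\C^n:\xi^2=k^2\},
\]
and we often omit $k$ from the notation. For $k>0$, $Q_k$ is a connected and simply connected complex manifold, and a holomorphic function on $Q_k$ is determined by its restriction to $k\Sp$. The null cone $Q_0$ is irreducible, since $n\ge3$.

For a function $g$ of $k$ and of complex variables $z$, we put $g^*(k,z)=\overline{g(\bar k,\bar z)}$. For $k>0$ we have $T_{-k}(w,\overline{w'})=\overline{T_k(w',\bar w)}$, and the resolvent identity and \eqref{eq_stone} give, with either choice of signs,
\[
T_{-k}(w,w')-T_k(w,w')=ic_k\int_{\Sp}T_{\pm k}(e_{k\nu},w')\,T_{\mp k}(w,e_{-k\nu})\,d\nu .
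\]
We shall use two cases of this formula. The first is the unitarity relation
\begin{equation}
\label{eq_unit}
f^*(\eta,\xi)-f(\xi,\eta)=iG(\xi,\eta),\qquad G(\xi,\eta):=c_k\int_{\Sp}f(\xi,k\nu)f^*(\eta,k\nu)\,d\nu .
\end{equation}
The second is the optical theorem
\begin{equation}
\label{eq_optical}
-2\Im T_k(w,\bar w)=c_k\int_{\Sp}|T_k(w,e_{-k\nu})|^2\,d\nu .
\end{equation}

Objects associated with $(A_j,q_j)$ will carry the index $j$. The following consequence of Theorem A is standard.

\begin{lem}
\label{lem_KU}
If $f_1=f_2$ on $k\Sp\times k\Sp$ for one $k>0$, then $dA_1=dA_2$ and $q_1=q_2$.
\end{lem}

\begin{proof}
The operator $(1+R_0(k)V_j)^{-1}$ maps the $H^1(B)$ solutions of $(\Delta+k^2)w=0$ bijectively onto the $H^1(B)$ solutions of $L_ju_j=k^2u_j$. If $w=e_{k\omega}$, $\omega\in\Sp$, then Rellich's lemma shows that $u_1=u_2$ in a fixed neighborhood of $\p B$. These plane waves span a dense subspace of the solutions $w$, so the same holds for every $w$. Hence $L_{A_1,q_1-k^2}$ and $L_{A_2,q_2-k^2}$ have the same Cauchy data on $\p B$, and Theorem A applies.
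\end{proof}

We shall also use the following remark several times:
\begin{equation}
\label{eq_flat}
\text{if }\mu\in H^1_{\rm loc}(\R^n),\ |\mu|=1\text{ and }(D+A)\mu=0,\text{ then }dA=0 .
\end{equation}
Indeed, $\mu$ is then Lipschitz, so that $\mu=e^{-i\psi}$ with $\nabla\psi=A$.

Let us turn to zero energy. The solutions of $Lu=0$ which tend to a constant $c$ at infinity are the solutions of $u+R_0(0)Vu=c$. They satisfy
\begin{equation}
\label{eq_zero}
u(x)=c-\frac{\langle Vu,1\rangle}{(n-2)|\Sp|}|x|^{2-n}+\mathcal O(|x|^{1-n}),
\end{equation}
and by Green's formula,
\begin{equation}
\label{eq_green}
\int\big(|(D+A)u|^2+q|u|^2\big)\,dx=\bar c\,\langle Vu,1\rangle .
\end{equation}
So $(A,q)$ is strongly nondegenerate exactly when $1+R_0(0)V$ is invertible and $\alpha:=f(0,0,0)\ne0$. By \eqref{eq_green}, $\alpha$ is real.

\begin{lem}
\label{lem_generic}
A strongly nondegenerate pair is nondegenerate. Every nontrivial pair with $q\ge0$ is strongly nondegenerate. Among the pairs supported in a given closed ball $B'$, the strongly nondegenerate ones form an open dense set for the $L^\infty$ norm.
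\end{lem}

\begin{proof}
The first assertion is immediate from the definitions. If $q\ge0$ and the right hand side of \eqref{eq_green} vanishes, then $(D+A)u=0$, $|u|=|c|$ and $qu=0$. For $c=0$ this gives $u=0$. For $c=1$ it shows, by \eqref{eq_flat}, that the pair is trivial. This proves the second assertion. Openness is clear. The pair $(A,q+t1_{B'})$ is strongly nondegenerate for large $t$, and hence, by the analytic Fredholm theorem, for all real $t$ outside a discrete set.
\end{proof}

\section{Incident waves which are not scattered}
\label{sec_unsc}

Let $\eta\in\C^n$, and let $h$ be a polynomial with $(-\Delta+2\eta\cdot D)h=0$. We call the wave $e_\eta h$ \emph{unscattered} if there is $r\in H^1_0(B)$ such that $P_\eta(h+r)=0$ in $\R^n$. Such an $r$ is unique. If $\eta\in Q_k$, $k>0$, and $T_k(e_\eta h,e_{-k\nu})=0$ for all $\nu\in\Sp$, then $e_\eta h$ is unscattered by Rellich's lemma, and
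\begin{equation}
\label{eq_r}
h+r=e_{-\eta}(1+R_0(k)V)^{-1}(e_\eta h)\quad\text{in }B.
\end{equation}

Let $\tau=|\eta|$. We have $P_\eta r=-(V+2\eta\cdot A)h$. For fixed $h$ and large $\tau$, the $\|\cdot\|_{-1,\tau}$ norm of the right hand side is $\mathcal O(1)$, and it is $\mathcal O(1/\tau)$ if $A=0$. By Proposition \ref{prop_carleman} and the remark after it,
\begin{equation}
\label{eq_r_bound}
\|r\|+(1+\tau)^{-1}\|Dr\|\le C_h,\qquad\text{and}\qquad \|r\|\le C_h(1+\tau)^{-1}\ \text{ if }A=0 .
\end{equation}
These bounds will allow us to apply Liouville's theorem in the variable $\eta$.

\begin{lem}
\label{lem_hyperplane}
Let $\mu-1\in H^1_0(B)$. If $P_\eta\mu=0$ for all $\eta$ in a complex affine hyperplane of $\C^n$, then $(A,q)$ is trivial.
\end{lem}

\begin{proof}
We have $\zeta\cdot(D+A)\mu=0$ for all $\zeta$ in a linear hyperplane $W$. Since $n\ge3$, $W$ contains a nonzero real vector. The function $|\mu|^2$ is constant in the direction of this vector, so $|\mu|=1$. Hence $\tilde A=\bar\mu(D+A)\mu$ is a real, compactly supported $L^2$ vector field. It annihilates $W$, so $\tilde A=\beta v$ with a real function $\beta$ and a fixed real unit vector $v$. Testing $P_\eta\mu=0$ against $\bar\mu\phi$, $\phi\in C_0^\infty$, we get
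\[
-i\operatorname{div}\tilde A+|\tilde A|^2+q+2\eta\cdot\tilde A=0 .
\]
The imaginary part reads $v\cdot\nabla\beta=2(v\cdot\Im\eta)\beta$. As $\beta$ has compact support, $\beta=0$. Thus $q=0$, and $dA=0$ by \eqref{eq_flat}.
\end{proof}

\begin{prop}
\label{prop_hypersurface}
Let $k>0$, and assume that $f(\cdot,k\omega)\not\equiv0$ on $Q_k$ for each $\omega\in\Sp$. Then there is no closed complex analytic hypersurface $Z\subset Q_k$ such that $f=0$ on $Q_k\times Z$.
\end{prop}

\begin{proof}
The assumption implies that $(A,q)$ is not trivial. Suppose that $Z$ exists. We may take it irreducible. It has dimension $n-2\ge1$, so it is unbounded. For $\eta\in Z$ the wave $e_\eta$ is unscattered. By \eqref{eq_r} and \eqref{eq_r_bound}, the corresponding $r_\eta\in L^2(B)$ is a bounded holomorphic function of $\eta\in Z$.

If $dA=0$, a gauge transformation reduces us to $A=0$. Then $r_\eta\to0$ at infinity in $Z$, and $r_\eta=0$ by the maximum principle. This gives $q=0$, a contradiction.

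Let $dA\ne0$. Then there are $p\in\R^n$ and a real unit vector $v_1\perp p$ with $v_1\cdot\hat A(p)\ne0$. Choose a real unit vector $v_2$ orthogonal to $v_1$ and $p$. Let $\eta''\in\C^{n-2}$ be the component of $\eta$ orthogonal to $v_1$ and $v_2$. We claim that
\begin{equation}
\label{eq_proper}
|\eta|\le C(1+|\eta''|),\qquad\eta\in Z .
\end{equation}

If not, there are $\eta_j\in Z$ such that $\tau_j=|\eta_j|\to\infty$ and $\eta_j/\tau_j$ converges to a null vector in $\C v_1+\C v_2$. This limit is a nonzero multiple of $\zeta=v_1\pm iv_2$, for one choice of sign. By \eqref{eq_r_bound}, along a subsequence $r_{\eta_j}\rightharpoonup r$ and $\tau_j^{-1}Dr_{\eta_j}\rightharpoonup0$ weakly in $L^2$. Dividing $P_{\eta_j}(1+r_{\eta_j})=0$ by $\tau_j$ and passing to the limit, we obtain
\[
\zeta\cdot(D+A)(1+r)=0,\qquad r=0\text{ outside }B .
\]
On almost every plane parallel to $v_1$ and $v_2$, this is a $\bar\p$-equation. On such a plane, let $\Phi$ be the continuous solution of $\zeta\cdot\nabla\Phi=-i\zeta\cdot A$ which tends to $0$ at infinity, given by the Cauchy transform. Then $e^{-\Phi}(1+r)$ is entire and tends to $1$, so $e^{\Phi}=1+r$. Hence $\Phi$ has compact support, and the integral of $\zeta\cdot A$ over the plane is zero. Since $A$ is real, the same is true of $v_1\cdot A$. This gives $v_1\cdot\hat A(p)=0$, a contradiction, and \eqref{eq_proper} follows.

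By \eqref{eq_proper}, the projection $\eta\mapsto\eta''$ is proper on $Z$, so it is a finite branched covering of $\C^{n-2}$, see \cite{Ch}. For $\phi\in L^2(B)$, the elementary symmetric functions of the values of $\langle r_\eta,\phi\rangle$ on a fiber are bounded entire functions of $\eta''$, hence constants. As $Z$ is connected, $\mu=1+r_\eta$ does not depend on $\eta\in Z$.

The equation $P_\eta\mu=0$ is affine in $\eta$, so it holds on the affine hull of $Z$. By Lemma \ref{lem_hyperplane}, this hull has dimension $n-2$. Thus $Z=\eta_0+W$ with a linear space $W$. Since $Z\subset Q_k$, the space $W$ is totally isotropic and lies in $\eta_0^\perp$, on which the bilinear form is nondegenerate. Hence $n-2\le(n-1)/2$, that is, $n=3$, and $W=\C\zeta'$ with $\zeta'\in Q_0$. Now $\eta_0\in(\zeta')^\perp=\C\zeta'+\C\omega$, where $\omega$ is a real unit vector orthogonal to $\Re\zeta'$ and $\Im\zeta'$. So $Z$ contains $k\omega$ or $-k\omega$, contrary to the assumption.
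\end{proof}

This result enters through the following lemma. A function on $Q_k$ is said to be of exponential type if it is holomorphic and $\mathcal O(e^{C|\xi|})$ for some $C$. The same terminology applies on $Q_k\times Q_k$.

\begin{lem}
\label{lem_translation}
Let $k>0$, and let $f$ be a holomorphic function on $Q_k\times Q_k$ which does not vanish identically on $Q_k\times Z$ for any hypersurface $Z\subset Q_k$. Let $a$ be a quotient of two functions of exponential type on $Q_k$, with $aa^*=1$. If $g(\xi,\eta)=a(\xi)f(\xi,\eta)/a(\eta)$ is holomorphic, then $a(\xi)=ce^{-iy\cdot\xi}$ with $y\in\R^n$ and $|c|=1$.
\end{lem}

\begin{proof}
If $Z$ were a component of the zero divisor of $a$, the identity $a(\xi)f(\xi,\eta)=a(\eta)g(\xi,\eta)$ would give $f=0$ on $Q_k\times Z$. So $a$ has no zeros. Since $aa^*=1$, it has no poles either. Thus $a=e^{i\psi}$, where $\psi$ is holomorphic on $Q_k$ and real on $k\Sp$.

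Let $\xi\in k\Sp$ be a point where the denominator of $a$ is not zero, and let $v_1,v_2$ be orthonormal tangent vectors at $\xi$. The line $\xi+s(v_1+iv_2)$, $s\in\C$, lies in $Q_k$. On it, $a$ is entire and zero free, and it is of exponential type by Lindel\"of's theorem on quotients. So $\psi$ is affine on this line. This means that the Riemannian Hessian of $\psi|_{k\Sp}$ satisfies $\nabla^2\psi(v_1+iv_2,v_1+iv_2)=0$. Such points $\xi$ are dense, so $\nabla^2\psi$ is everywhere a multiple of the metric. After rescaling to the unit sphere, Bochner's formula gives $\|\Delta_{\Sp}\psi\|^2=(n-1)\|\nabla\psi\|^2$. Hence $\psi$ contains only spherical harmonics of degrees $0$ and $1$.
\end{proof}

We need one more family of waves. Let $\mathcal H$ be the space of complex harmonic polynomials in $x_1,\dots,x_{n-1}$.

\begin{prop}
\label{prop_beams}
Let $\mathcal H_0\subset\mathcal H$ be a subspace of finite codimension. If $e^{ikx_n}h$ is unscattered for all $h\in\mathcal H_0$ and all $k>0$, then $(A,q)$ is trivial.
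\end{prop}

\begin{proof}
Let $h\in\mathcal H_0$, $h\ne0$, and write $P(k)=L+2k(D_n+A_n)$. The operator $P(k):H^1_0(B)\to H^{-1}(\R^n)$ is bounded from below, so it has a holomorphic left inverse near every $k\in\C$. Hence the set of $k\in\C$ for which $e^{ikx_n}h$ is unscattered is locally the zero set of a vector valued holomorphic function. It contains $(0,\infty)$, so it is all of $\C$, and $r=r(k)$ is entire. By \eqref{eq_r_bound} and Liouville's theorem, $r$ is independent of $k$. Therefore
\[
(D_n+A_n)(h+r)=0,\qquad L(h+r)=0 .
\]

The first equation gives $h+r=h\mu$, where $\mu=\exp(-i\int_{-\infty}^{x_n}A_n)$ does not depend on $h$. On $\{h\ne0\}$ we have $\mu\in H^1_{\rm loc}$, the vector field $\tilde A=\bar\mu(D+A)\mu$ is real, and $\tilde A_n=0$. There the second equation becomes
\begin{equation}
\label{eq_beam}
2\tilde A\cdot Dh+(D\cdot\tilde A+|\tilde A|^2+q)h=0 .
\end{equation}
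Fix $j<l<n$. Since $\mathcal H_0$ has finite codimension, it contains two linearly independent polynomials $h,h'$ in the variable $x_j+ix_l$. By \eqref{eq_beam}, $\tilde A\cdot\nabla(h'/h)=0$, that is, $\tilde A_j+i\tilde A_l=0$ almost everywhere. As $\tilde A$ is real, we conclude that $\tilde A=0$, and then $q=0$ by \eqref{eq_beam}.

For the polynomials $h$ just used, $\{h=0\}$ is a finite union of affine subspaces of codimension two. Outside this set $\nabla\mu=-iA\mu$ is bounded. So $\mu$ is Lipschitz on $\R^n$, and $dA=0$ by \eqref{eq_flat}.
\end{proof}

\section{Recovery of the phase}
\label{sec_phase}

Let $k>0$. Let $f_1,f_2\not\equiv0$ be holomorphic functions on $Q_k\times Q_k$ which satisfy \eqref{eq_unit} and have the same modulus at real points, so that $f_1f_1^*=f_2f_2^*$. Put
\[
f_3=-f_2^* .
\]
Since $G_2^*(\xi,\eta)=G_2(\eta,\xi)$, the function $f_3$ also satisfies \eqref{eq_unit}, with $G_3=G_2^*$. For $j=2,3$ we introduce the quotient $U_j=f_j/f_1$, which satisfies $U_jU_j^*=1$, and its cross ratio
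\[
X_j(\xi,\eta,\zeta,\zeta')=\frac{U_j(\xi,\zeta)\,U_j(\eta,\zeta')}{U_j(\xi,\zeta')\,U_j(\eta,\zeta)} .
\]
The cross ratio does not change when $U_j$ is multiplied by a function of one of its two variables. We fix $\nu_0\in\Sp$ and set $a_j(\xi)=U_j(\xi,k\nu_0)$. Our aim is to show that $U_j(\xi,\eta)=a_j(\xi)/a_j(\eta)$ for $j=2$ or for $j=3$. For $j=1,2,3$, let
\[
\Pi_j(\xi,\eta,\zeta,\zeta')=f_j(\xi,\zeta)f_j^*(\eta,\zeta)f_j^*(\xi,\zeta')f_j(\eta,\zeta').
\]

\begin{lem}
\label{lem_key}
Let $\xi,\eta\in Q_k$ be such that $f_1(\xi,\eta)\ne0$, and such that $f_1f_1^*\ne0$ at $(\xi,k\nu)$ and $(\eta,k\nu)$ for all $\nu\in\Sp$. Then, for $j=2,3$,
\begin{equation}
\label{eq_Gj}
G_j(\xi,\eta)=\frac{a_j(\xi)}{a_j(\eta)}\,c_k\int_{\Sp}X_j(\xi,\eta,k\nu,k\nu_0)f_1(\xi,k\nu)f_1^*(\eta,k\nu)\,d\nu .
\end{equation}
Moreover,
\begin{equation}
\label{eq_key}
(U_2G_1-G_2)(U_3G_1-G_3)=-\frac{c_k^2}{2}\,\frac{f_1^*(\eta,\xi)}{f_1(\xi,\eta)}\iint\Pi_1\,(X_2-1)(X_3-1)\,d\nu\,d\nu',
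\end{equation}
where the left hand side is evaluated at $(\xi,\eta)$, the integrand at $(\xi,\eta,k\nu,k\nu')$, and the integral is over $\Sp\times\Sp$.
\end{lem}

\begin{proof}
Formula \eqref{eq_Gj} follows from the definition of $G_j$ and from $U_j^*=1/U_j$.

Write $p_j=f_j(\xi,\eta)$ and $s_j=f_j^*(\eta,\xi)$, viewed as functions of $(\xi,\eta)$. Then $iG_j=s_j-p_j$, and the products $p_jp_j^*$ and $s_js_j^*$ do not depend on $j$. Therefore
\begin{align*}
(f_2G_1-f_1G_2)(f_3G_1-f_1G_3)&=(p_2s_1-p_1s_2)(p_2^*s_1-p_1s_2^*)\\
&=p_1s_1\big((p_1^*s_1+p_1s_1^*)-(p_2^*s_2+p_2s_2^*)\big)\\
&=p_1s_1(G_2G_2^*-G_1G_1^*).
\end{align*}
Next, $G_jG_j^*=c_k^2\iint\Pi_j\,d\nu\,d\nu'$, and interchanging $\nu$ and $\nu'$ turns $\Pi_j$ into $\Pi_j^*$. We have $\Pi_2=X_2\Pi_1$ and $\Pi_2^*=\Pi_3=X_3\Pi_1$. Since $\Pi_1\Pi_1^*=\Pi_2\Pi_2^*$, also $\Pi_1^*=X_2X_3\Pi_1$. Hence
\[
G_1G_1^*-G_2G_2^*=\frac{c_k^2}2\iint(\Pi_1+\Pi_1^*-\Pi_2-\Pi_2^*)=\frac{c_k^2}2\iint\Pi_1(X_2-1)(X_3-1).
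\]
Combining the two formulas and dividing by $p_1^2$, we get \eqref{eq_key}.
\end{proof}

To compare the two sides of \eqref{eq_key} as $k\to0$, we need a notion of order of vanishing. Let $\mathcal A_d$ be the ring of functions $g(k,z)$, defined for small $k>0$ and $z\in (Q_k)^d$, of the form
\begin{equation}
\label{eq_class}
g(k,z)=F(k,k\log k,z),
\end{equation}
where $F$ is holomorphic on $\Omega\times\C^{nd}$ for some neighborhood $\Omega$ of $0$ in $\C^2$. Functions which agree for all small $k$ are identified. By an \emph{approach} to $z^0\in(Q_0)^d$ we mean a family $z(k)\in(Q_k)^d$ which tends to $z^0$ as $k\to0$. Every $z^0$ has an approach. We use the convention $k^{\infty}=0$.

\begin{lem}
\label{lem_order}
The ring $\mathcal A_d$ is an integral domain. It carries a valuation $\ord$ with values in $\{0,1,2,\dots,\infty\}$, infinite only at $g=0$, with the following properties.
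\begin{itemize}
\item[(i)] If $g\ne0$, then $|g(k,z(k))|=k^{\ord g+o(1)}$ along every approach to any $z^0$ outside a proper analytic subset of $(Q_0)^d$.
\item[(ii)] $|g(k,z)-g(k,z')|\le k^{\ord g-o(1)}|z-z'|$, uniformly for $z,z'\in(Q_k)^d$ in a bounded set.
\end{itemize}
\end{lem}

\begin{proof}
For each of the $d$ vector variables $\xi$, write $F=F_0+\xi_nF_1$ with $F_0,F_1$ even in $\xi_n$, and replace $\xi_n^2$ by $k^2-\xi_1^2-\dots-\xi_{n-1}^2$ in $F_0$ and $F_1$. This does not change $g$. So we may assume that $F$ is affine in the last coordinate of each vector variable. A nonzero entire function of $z$ with this property does not vanish identically on $(Q_0)^d$, because $Q_0$ has two distinct points over a generic $(\xi_1,\dots,\xi_{n-1})$.

The Taylor series of $F$ gives $g=\sum_{0\le l\le m}k^m(\log k)^lg_{ml}(z)$. If $g\ne0$, take the least $m$, and then the largest $l$, for which $g_{ml}\ne0$. Then
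\[
F(k,k\log k,z)=k^m(\log k)^l(g_{ml}(z)+o(1)),
\]
locally uniformly on $\C^{nd}$, together with all derivatives in $z$. We put $\ord g=m$ and obtain (i) and (ii). Since $(Q_0)^d$ is irreducible, it is not a finite union of proper analytic subsets. So (i) shows that $\ord$ is well defined, that it is a valuation, and that there are no zero divisors.
\end{proof}

The valuation and property (i) extend to the field of fractions $\mathcal K_d$ of $\mathcal A_d$. Property (ii) extends to fractions whose denominator depends only on $k$. The order does not change under $g\mapsto g^*$, under permutations of the vector variables, or when further vector variables are added.

\begin{lem}
\label{lem_low}
For every $(A,q)\in\mathcal V$, the amplitude $f$ belongs to $\mathcal K_2$, with a denominator depending only on $k$. If $(A,q)$ is nondegenerate, then $b(\xi)=f(\xi,k\nu_0)\in\mathcal K_1$ satisfies $\ord b=\ord f<\infty$.
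\end{lem}

\begin{proof}
By \eqref{eq_R0}, $1+R_0(k)V$ is the value at $(k,k\log k)$ of a holomorphic family of Fredholm operators of index zero. It is invertible for $k>0$. Taking the Schur complement with respect to the kernel and cokernel at the origin, and using Cramer's rule, we get
\begin{equation}
\label{eq_cramer}
(1+R_0(k)V)^{-1}=\frac{E(k,k\log k)}{\delta(k,k\log k)}
\end{equation}
for small $k>0$. Here $E$ and the scalar function $\delta$ are holomorphic near $0\in\C^2$. This proves the first assertion.

For the second one, put $g(\xi,\eta)=\langle VE(0,0)e_\eta,e_{-\xi}\rangle$. It suffices to show that $g(\cdot,0)\not\equiv0$ on $Q_0$, since then $\delta f$ and $\delta b$ both have order zero.

Assume first that $1+R_0(0)V$ is invertible. Then $\delta=1$ and $g(\xi,0)=\widehat{Vu}(\xi)$, where $u+R_0(0)Vu=1$. The polynomials $(x\cdot\xi)^m$, $\xi\in Q_0$, span the harmonic polynomials. So if $\widehat{Vu}=0$ on $Q_0$, then $Vu$ annihilates all harmonic polynomials, and $R_0(0)Vu=0$ outside $B$. Then $u=1$ near infinity, which is excluded.

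Assume now that $1+R_0(0)V$ has a kernel. By \eqref{eq_zero} and nondegeneracy, $\phi\mapsto\widehat{V\phi}(0)$ is injective on the kernel. So the kernel is spanned by one function $\phi$, with $\widehat{V\phi}(0)\ne0$. The functional $w\mapsto\langle Vw,\bar\phi\rangle$ annihilates the range of $1+R_0(0)V$, and its value at $w=1$ is $\overline{\widehat{V\phi}(0)}\ne0$. Therefore $E(0,0)w=c\langle Vw,\bar\phi\rangle\phi$ with $c\ne0$, and $g(0,0)=c|\widehat{V\phi}(0)|^2\ne0$.
\end{proof}

\begin{prop}
\label{prop_phase}
Let $(A_1,q_1),(A_2,q_2)\in\mathcal V$, with $(A_1,q_1)$ nondegenerate, and assume that $\sigma_{A_1,q_1}=\sigma_{A_2,q_2}$ everywhere. Then there is $j\in\{2,3\}$ such that for all small $k>0$,
\begin{equation}
\label{eq_phase}
f_j(k,\xi,\eta)=e^{-iy(k)\cdot(\xi-\eta)}f_1(k,\xi,\eta)\quad\text{on }Q_k\times Q_k,
\end{equation}
with some $y(k)\in\R^n$.
\end{prop}

\begin{proof}
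Let $m_0=\ord f_1$ and $b_j(\xi)=f_j(\xi,k\nu_0)$. The products $f_jf_j^*$ and $b_jb_j^*$ do not depend on $j$. So Lemma \ref{lem_low} gives
\[
\ord f_j=\ord b_j=m_0<\infty,\qquad j=1,2,3 .
\]
In particular $U_j$, $a_j$ and $X_j$ have order zero. Put
\[
m_j=\ord(X_j-1)\in\{0,1,\dots,\infty\},\qquad j=2,3,
\]
the order being taken in $\mathcal K_4$.

In the estimates below, $(\xi,\eta)=(\xi(k),\eta(k))$ is an approach to a point of $Q_0\times Q_0$. We choose this point so that Lemma \ref{lem_order}(i) applies to the finitely many nonzero elements of $\mathcal K_2$ which occur in the proof. By Lemma \ref{lem_order}(ii), $|f_j(\xi,k\nu)-b_j(\xi)|\le k^{m_0+1-o(1)}$. Hence
\begin{equation}
\label{eq_swave}
f_j(\xi,k\nu)=b_j(\xi)(1+o(1)),\qquad |b_j(\xi)|=k^{m_0+o(1)},
\end{equation}
uniformly in $\nu\in\Sp$. The same holds with $\eta$ in place of $\xi$, and for $f_j^*$ and $b_j^*$. So Lemma \ref{lem_key} applies for small $k$, and
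\begin{equation}
\label{eq_size}
|G_j(\xi,\eta)|=c_kk^{2m_0+o(1)},\qquad|\Pi_1(\xi,\eta,k\nu,k\nu')|=k^{4m_0+o(1)} .
\end{equation}
By \eqref{eq_unit} and \eqref{eq_size}, each $G_j$ is a nonzero element of $\mathcal K_2$.

We next show that $X_j-1$ gains one power of $k$ when its last two arguments are real. Write $X_j-1=N_j/F_j$, where
\[
F_j=f_j(\xi,\zeta')f_j(\eta,\zeta)f_1(\xi,\zeta)f_1(\eta,\zeta').
\]
Then $N_j\in\mathcal K_4$ has a denominator depending only on $k$, has order $4m_0+m_j$, and vanishes for $\zeta=\zeta'$. We apply Lemma \ref{lem_order}(ii) to $N_j$, using $|k\nu-k\nu'|\le2k$, and we apply \eqref{eq_swave} to $F_j$. This gives
\begin{equation}
\label{eq_gain}
|X_j(\xi,\eta,k\nu,k\nu')-1|\le k^{m_j+1-o(1)},
\end{equation}
uniformly in $\nu,\nu'\in\Sp$.

For $j=2,3$, define $\rho_j,z_j\in\mathcal K_2$ by
\[
\frac{G_j}{G_1}=\frac{a_j(\xi)}{a_j(\eta)}(1+\rho_j),\qquad z_j=\frac{U_jG_1}{G_j}.
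\]
By \eqref{eq_Gj}, \eqref{eq_swave}, \eqref{eq_size} and \eqref{eq_gain}, we have $\ord\rho_j\ge m_j+1$. Now divide \eqref{eq_key} by $G_2G_3$. The quotient $f_1^*(\eta,\xi)/f_1(\xi,\eta)$ has order zero, so \eqref{eq_size} and \eqref{eq_gain} give
\[
\ord(z_2-1)+\ord(z_3-1)\ge(m_2+1)+(m_3+1).
\]
Hence $\ord(z_j-1)\ge m_j+1$ for at least one $j\in\{2,3\}$. This is also true when the right hand side is infinite, since then one of the terms on the left is infinite. For this $j$,
\[
U_j(\xi,\eta)=\frac{a_j(\xi)}{a_j(\eta)}\,z_j(1+\rho_j)=\frac{a_j(\xi)}{a_j(\eta)}(1+\rho),\qquad\ord\rho\ge m_j+1,
\]
as an identity in $\mathcal K_2$. So $X_j$ is the cross ratio of $1+\rho$, and
\[
m_j=\ord(X_j-1)\ge\ord\rho\ge m_j+1 .
\]
It follows that $m_j=\infty$ and $\rho=0$.

Thus $f_j(\xi,\eta)=a_j(\xi)f_1(\xi,\eta)/a_j(\eta)$ on $Q_k\times Q_k$ for all small $k$, with $a_j=b_j/b_1$. By \eqref{eq_swave}, the assumption of Proposition \ref{prop_hypersurface} holds for $f_1$ when $k$ is small. Lemma \ref{lem_translation} now gives \eqref{eq_phase}.
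\end{proof}

\section{Proof of Theorem \ref{thm_main}}
\label{sec_main}

The cross sections are real analytic on $(0,\infty)\times\Sp\times\Sp$, so they agree everywhere. If $(A_1,q_1)$ is trivial, then $f_1=f_2=0$, and Lemma \ref{lem_KU} gives the result. In view of Lemma \ref{lem_generic}, we may therefore assume that $(A_1,q_1)$ is nondegenerate. In particular, it is not trivial.

Suppose that \eqref{eq_phase} holds with $j=2$, and fix one small $k$. The right hand side of \eqref{eq_phase} is the amplitude of $(A_1,q_1)(\cdot-y(k))$, so the theorem follows from Lemma \ref{lem_KU}. It remains to exclude $j=3$. We assume that \eqref{eq_phase} holds with $j=3$, and show that $(A_1,q_1)$ is trivial.

\medskip
\emph{Step 1: $y(k)$ is constant.}
The functions $f_1(k,k\theta,k\omega)$ and $f_3(k,k\theta,k\omega)$, $\theta,\omega\in Q_1$, are meromorphic in $k\in\Lambda$, with poles in a discrete set independent of $\theta,\omega$. Choose two real points $(\theta_l,\omega_l)$, $l=1,2$, with $\theta_1\ne\pm\theta_2$, at which $f_1$ does not vanish identically in $k$. The logarithmic derivatives of $f_3/f_1$ with respect to $\theta$ at these points determine $y(k)$. So $y$ extends to a meromorphic function $\Lambda\to\C^n$, and \eqref{eq_phase} holds for all $k\in\Lambda$ outside a discrete set.

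Let $\zeta\in Q_0$, $\zeta\cdot\theta_l=0$. For $k$ outside a discrete set, the functions
\[
s\mapsto f_j(k,k\theta_l+s\zeta,k\omega_l),\qquad j=1,3,
\]
are entire and not identically zero. They have exponential type at most $R|\zeta|$, since $f_j(k,\cdot,\eta)$ is the Fourier transform of a distribution supported in $B$. Their quotient is a constant multiple of $e^{-isy(k)\cdot\zeta}$. Their indicator diagrams are thus nonempty subsets of a disc of radius $R|\zeta|$, and differ by a translation of length $|y(k)\cdot\zeta|$. Hence $|y(k)\cdot\zeta|\le2R|\zeta|$. These vectors $\zeta$ span $\C^n$, so $y$ is bounded. As $\Lambda$ is biholomorphic to $\C$, $y$ is a real constant.

We translate $(A_1,q_1)$ by $y$, and enlarge $B$ if necessary. Then $f_1=-f_2^*$ on $Q_k\times Q_k$ for all $k>0$. Let $Jw(x)=\overline{w(-x)}$, so that $Je_\eta=e_{\bar\eta}$. By the density of plane waves,
\begin{equation}
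\label{eq_twin}
T_{1,k}(w,\bar w)=-\overline{T_{2,k}(Jw,\overline{Jw})}
\end{equation}
for all $w\in H^1(B)$ with $(\Delta+k^2)w=0$. Taking complex conjugates, we see that \eqref{eq_twin} holds for $k<0$ as well.

\medskip
\emph{Step 2: the forward amplitudes are rational in $k$.}
For $h\in\mathcal H$ and $\Im k\ge0$, $k\ne0$, let
\[
M_j(k;h)=T_{j,k}(e^{ikx_n}h,\,e^{-ikx_n}\bar h),\qquad j=1,2 .
\]
Since $L_j\ge-\frac12\Delta-C1_B$, the self-adjoint operators $L_1,L_2$ have finitely many negative eigenvalues. Let $p(k)=\prod(k^2-\lambda)$, the product being taken over all of them. We claim that
\begin{equation}
\label{eq_forward}
|p(k)M_j(k;h)|\le C_h(1+|k|)^N\Big(1+\frac1{\Im k}\Big)^N,\qquad\Im k>0,
\end{equation}
with an integer $N$ independent of $h$.

We drop the index $j$, and write $k=s+it$, $t>0$. Then
\[
V(1+R_0(k)V)^{-1}=V-V(L-k^2)^{-1}V .
\]
For $t\le1+\|q\|_{L^\infty}$, the estimate \eqref{eq_forward} follows from the spectral theorem, because $\operatorname{dist}(k^2,[0,\infty))\ge t^2$.

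For larger $t$ we use an exponential weight, as in \cite{CT}. Put $\beta=t-1$. Let $F\in H^{-1}_{\bar B}$ and $u=(L-k^2)^{-1}F$. Since $u=R_0(k)(F-Vu)$ decays like $e^{-t|x|}$, we have $w=e^{\beta x_n}u\in H^1(\R^n)$, and
\[
\langle e^{\beta x_n}F,\bar w\rangle=\|(D+A)w\|^2+2i\beta\langle(D_n+A_n)w,\bar w\rangle+\int(q-\beta^2-k^2)|w|^2\,dx .
\]
Multiplying by $-\bar k$ and taking the imaginary part, we find
\begin{align*}
|k|\,|\langle e^{\beta x_n}F,\bar w\rangle|&\ge t\|(D+A)w\|^2-2\beta|s|\,\|(D+A)w\|\|w\|\\
&\qquad+t\big(|k|^2-\beta^2-\|q\|_{L^\infty}\big)\|w\|^2\\
&\ge\|(D+A)w\|^2+\|w\|^2 .
\end{align*}
So $\|e^{\beta x_n}u\|_{H^1}\le C|k|\,\|e^{\beta x_n}F\|_{H^{-1}}$. We take $F=V(e^{ikx_n}h)$. On $B$ the functions $e^{\pm(\beta+ik)x_n}$ are bounded uniformly in $k$, so we obtain $|M(k;h)|\le C_h|k|^3$. This proves \eqref{eq_forward}.

Since $J(e^{ikx_n}h)=e^{ikx_n}Jh$ for real $k$, the relation \eqref{eq_twin} gives $M_1(k;h)=-\overline{M_2(k;Jh)}$ on $\R\setminus\{0\}$. So $pM_1(\cdot\,;h)$ extends holomorphically to $\C\setminus\{0\}$, being equal to $-p(k)\overline{M_2(\bar k;Jh)}$ in the lower half-plane. The extension satisfies \eqref{eq_forward} with $|\Im k|$ in place of $\Im k$. The sub-mean value inequality for $\log|pM_1|$ on the disc with center $k$ and radius $|k|/2$ now gives
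\[
|p(k)M_1(k;h)|\le C_h(1+|k|)^N(1+|k|^{-1})^N .
\]
Hence $p(k)M_1(k;h)$ is a linear combination of the powers $k^m$, $|m|\le N$.

\medskip
\emph{Step 3: many waves are unscattered.}
By \eqref{eq_cramer}, for small $k>0$,
\[
\delta(k,k\log k)\,T_{1,k}(e^{ikx_n}h,e_{-k\nu})=\sum_{0\le l\le m}k^m(\log k)^l\,t_{ml}(h,\nu).
\]
Here $t_{ml}$ is linear in $h$, and is a polynomial of degree at most $m$ in $\nu$. Let $\mathcal H_0$ consist of those $h\in\mathcal H$ for which $t_{ml}(h,\cdot)=0$ whenever $m\le N+\ord\delta+2$. This is a finite set of linear conditions, so $\mathcal H_0$ has finite codimension.

Let $h\in\mathcal H_0$. Then $T_{1,k}(e^{ikx_n}h,e_{-k\nu})=\mathcal O(k^{N+1})$ as $k\to0$, uniformly in $\nu$. By \eqref{eq_optical}, $\Im(p(k)M_1(k;h))=\mathcal O(k^{N+1})$. By Step 2, this function of $k>0$ is a linear combination of the powers $k^m$, $|m|\le N$. So it vanishes identically. Using \eqref{eq_optical} once more, we see that $e^{ikx_n}h$ is unscattered for all $k>0$.

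Proposition \ref{prop_beams} shows that $(A_1,q_1)$ is trivial. This contradiction finishes the proof of Theorem \ref{thm_main}.

\section{Proofs of Theorems \ref{thm_one} and \ref{thm_obst}}
\label{sec_one}

At a single energy we cannot use orders of vanishing. We shall use \eqref{eq_key} at real points instead. The second amplitude is not subject to any a priori bound, and the required control of its phase comes from Hadamard's factorization theorem.

\begin{prop}
\label{prop_one}
Let $\alpha\in\R\setminus\{0\}$ and $C_0>0$. There is $k_0=k_0(n,\alpha,C_0)>0$ such that the following holds for $0<k<k_0$. Let $f_1,f_2$ be functions of exponential type on $Q_k\times Q_k$ which satisfy \eqref{eq_unit} and have the same modulus at real points. Assume that
\begin{equation}
\label{eq_hyp_one}
|f_1(\xi,\eta)|\le C_0e^{C_0(|\xi|+|\eta|)}\ \text{ on }Q_k\times Q_k,\qquad|f_1-\alpha|\le C_0k\ \text{ on }k\Sp\times k\Sp .
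\end{equation}
Then, in the notation of Section \ref{sec_phase}, $U_j(\xi,\eta)=a_j(\xi)/a_j(\eta)$ for $j=2$ or for $j=3$.
\end{prop}

\begin{proof}
All constants below depend only on $n$, $\alpha$ and $C_0$. Let $\varepsilon_j$ be the supremum of $|X_j-1|$ over $(k\Sp)^4$. We first show that
\begin{equation}
\label{eq_apriori}
\varepsilon_2+\varepsilon_3\le Ck^2 .
\end{equation}

Let $\xi,\eta\in k\Sp$, and let $\zeta,\zeta'\in Q_0$ be unit vectors with $\zeta\cdot\xi=\zeta'\cdot\eta=0$. The functions $\varphi_j(s)=f_j(\xi+s\zeta,\eta+s\zeta')$, $j=1,2,3$, are entire of exponential type. Each of them divides
\[
\varphi(s)=(f_1f_1^*)(\xi+s\zeta,\eta+s\zeta').
\]
We have $|\varphi(0)|\ge\alpha^2/2$ and $|\varphi(s)|\le Ce^{C|s|}$. By Jensen's formula, the zeros $s_l$ of $\varphi$ satisfy $\sum|s_l|^{-2}\le C$. By Hadamard's theorem, $(\log\varphi_j)''(0)=-\sum s_l^{-2}$, the sum being over the zeros of $\varphi_j$. So $|(\log\varphi_j)''(0)|\le C$.

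Replacing $\zeta'$ by $-\zeta'$ and subtracting, we bound the mixed derivative of $\log f_j$ at $(\xi,\eta)$, in the direction $\zeta$ in the first variable and $\zeta'$ in the second. Every real unit tangent vector has the form $(\zeta+\bar\zeta)/\sqrt2$ for such a $\zeta$. Hence $|\nabla_\xi\nabla_\eta\log f_j|\le C$ on $k\Sp\times k\Sp$. Integrating over a product of two arcs of length at most $\pi k$, we see that the cross ratio of each $f_j$ is $1+\mathcal O(k^2)$. This gives \eqref{eq_apriori}.

In the rest of the proof, $\xi,\eta\in k\Sp$. By \eqref{eq_hyp_one},
\[
f_1(\xi,k\nu)f_1^*(\eta,k\nu)=\alpha^2+\mathcal O(k),\qquad G_1=c_k|\Sp|\,(\alpha^2+\mathcal O(k)).
\]
Let $W_j(\xi,\nu)=X_j(\xi,k\nu_0,k\nu,k\nu_0)=1+\mathcal O(\varepsilon_j)$, and let $w_j(\xi)$ be its mean value in $\nu$. We have $X_j(\xi,\eta,k\nu,k\nu_0)=W_j(\xi,\nu)/W_j(\eta,\nu)$. In \eqref{eq_Gj} divided by $G_1$, this quotient is integrated against a complex measure of total mass $1$, whose density with respect to the normalized surface measure is $1+\mathcal O(k)$. Since $\varepsilon_j^2\le Ck\varepsilon_j$, we get
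\begin{equation}
\label{eq_ratio}
\frac{G_j}{G_1}(\xi,\eta)=\frac{a_j(\xi)w_j(\xi)}{a_j(\eta)w_j(\eta)}\big(1+\mathcal O(k\varepsilon_j)\big),\qquad j=2,3 .
\end{equation}

Put $z_j=U_jG_1/G_j$. Then $|z_j|=1+\mathcal O(k)$, and \eqref{eq_key} gives
\[
|z_2-1|\,|z_3-1|\le C\varepsilon_2\varepsilon_3 .
\]
Furthermore,
\[
z_3=-\bar z_2\,\frac{\bar f_1G_1}{f_1\bar G_1}=-\bar z_2+\mathcal O(k),
\]
because $\alpha$ is real. So at each point, one of $z_2,z_3$ is close to $1$ and the other one is close to $-1$. By connectedness, the index $j$ for which $z_j$ is close to $1$ is the same at all points. For this $j$ we have $z_j=1+\mathcal O(\varepsilon_2\varepsilon_3)=1+\mathcal O(k\varepsilon_j)$.

Hence $U_j=z_jG_j/G_1$ also has the form of the right hand side of \eqref{eq_ratio}. Taking its cross ratio, we obtain $\varepsilon_j\le Ck\varepsilon_j$. For small $k$ this gives $\varepsilon_j=0$. Then $w_j=1$, and $U_j(\xi,\eta)=a_j(\xi)/a_j(\eta)$ at real points, hence on $Q_k\times Q_k$.
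\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_one}]
By \eqref{eq_R0}, $R_0(k)-R_0(0)=\mathcal O(k)$. Since $1+R_0(0)V_1$ is invertible, \eqref{eq_hyp_one} holds for small $k$, with $\alpha=f_1(0,0,0)\ne0$. Propositions \ref{prop_one} and \ref{prop_hypersurface}, together with Lemma \ref{lem_translation}, show that after a translation of $(A_2,q_2)$ we have
\[
f_2=f_1\qquad\text{or}\qquad f_2=-f_1^*
\]
on $Q_k\times Q_k$. By Lemma \ref{lem_KU}, each alternative accounts for at most one equivalence class, and the first one gives the class of $(A_1,q_1)$.

Translations do not change $f(k,k\omega,k\omega)$, and $\Re f_1(k,k\omega,k\omega)\ne0$. So the second alternative is impossible in case (i).

In case (ii) we use a sign property of the far field operator, an idea which is employed for the same purpose in \cite{XZZ}. Let $q_1,q_2\ge0$; the other sign is treated in the same way. Let $\mathcal P$ be the linear span of the waves $e_{k\omega}$, $\omega\in\Sp$. For $w\in\mathcal P$, put $\phi=q_j^{1/2}(1+R_0(k)q_j)^{-1}w$. Then
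\begin{equation}
\label{eq_sign}
T_{j,k}(w,\bar w)=\|\phi\|^2+(\phi,\mathcal C_j\phi),
\end{equation}
where $\mathcal C_j=q_j^{1/2}R_0(k)q_j^{1/2}$ is compact on $L^2$. If $\phi=0$, then $q_jw=0$. As $q_j\ne0$ and $w$ is real analytic, the map $w\mapsto\phi$ is injective. By \eqref{eq_sign}, $\Re T_{j,k}(w,\bar w)$ is positive definite on a subspace of finite codimension in $\mathcal P$, for $j=1$ and for $j=2$. The second alternative implies \eqref{eq_twin} on $\mathcal P$. Since $\mathcal P$ has infinite dimension and $J\mathcal P=\mathcal P$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_obst}]
We recall some standard facts, see \cite{CK,McL}. Let $K$ be an obstacle, let $w$ be an entire solution of $(\Delta+k^2)w=0$, and let $\phi\in H^{-1/2}(\p K)$ be the exterior normal derivative of the corresponding total field. The scattered field is minus the single layer potential of $\phi$, so that $S_k\phi=w$ on $\p K$. Here $S_k:H^{-1/2}(\p K)\to H^{1/2}(\p K)$ is the single layer operator. The operator $S_0$ is positive and coercive, and $S_k-S_0$ is compact and of norm $\mathcal O(k)$.

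Put $T_k(w,w')=\langle\phi,w'\rangle_{\p K}$. The amplitude $f=T_k(e_\eta,e_{-\xi})$ is of exponential type on $Q_k\times Q_k$, is real analytic in $k>0$, and satisfies \eqref{eq_unit}. Two obstacles with the same amplitude at one $k>0$ coincide, by Schiffer's theorem \cite[Theorem 5.1]{CK}.

By analyticity in $k$, it suffices to consider one small wave number. For small $k$ we have $f_1=\langle S_k^{-1}e_\eta,e_{-\xi}\rangle_{\p K_1}$. So \eqref{eq_hyp_one} holds with $\alpha=\langle S_0^{-1}1,1\rangle_{\p K_1}>0$. Moreover, $f_1(\cdot,\eta)\not\equiv0$ for every $\eta\in Q_k$. Otherwise the scattered field would vanish by Rellich's lemma, and $e_\eta$ would vanish on $\p K_1$.

Proposition \ref{prop_one} and Lemma \ref{lem_translation} now show that, after a translation of $K_2$, either $f_2=f_1$ or $f_2=-f_1^*$. We have $T_{j,k}(w,\bar w)=\langle\phi,\overline{S_k\phi}\rangle_{\p K_j}$. This is of the form \eqref{eq_sign} if $H^{-1/2}(\p K_j)$ is given the scalar product defined by $S_0$. The map $w\mapsto\phi$ is injective, since $\phi=0$ implies that $w$ has zero Cauchy data on $\p K_j$. So the second alternative is excluded as in the previous proof. Hence $f_2=f_1$, and $K_2=K_1$.
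\end{proof}

\end{document}
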